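\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\usepackage[utf8]{inputenc}\usepackage[T1]{fontenc}\usepackage{lmodern}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*}
\numberwithin{equation}{section}

\newcommand{\IC}{\mathbb C}\newcommand{\IZ}{\mathbb Z}\newcommand{\IR}{\mathbb R}
\newcommand{\IQ}{\mathbb Q}\newcommand{\IN}{\mathbb N}\newcommand{\IT}{\mathbb T}
\newcommand{\IF}{\mathbb F}\newcommand{\IK}{\mathbb K}\newcommand{\IL}{\mathbb L}
\newcommand{\CB}{\mathcal B}\newcommand{\CD}{\mathcal D}\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}\newcommand{\CH}{\mathcal H}\newcommand{\CI}{\mathcal I}
\newcommand{\CK}{\mathcal K}\newcommand{\CL}{\mathcal L}\newcommand{\CM}{\mathcal M}
\newcommand{\CN}{\mathcal N}\newcommand{\CQ}{\mathcal Q}\newcommand{\CR}{\mathcal R}
\newcommand{\CZ}{\mathcal Z}\newcommand{\sH}{\mathsf H}
\renewcommand{\phi}{\varphi}\newcommand{\eps}{\varepsilon}
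\newcommand{\cstar}{\ensuremath{\mathrm C^*}}
\newcommand{\un}[1]{\|#1\|_{2,u}}
\DeclareMathOperator{\id}{id}\DeclareMathOperator{\ad}{Ad}\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\ch}{ch}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{thmi}{Theorem}\renewcommand{\thethmi}{\Alph{thmi}}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{nota}[theorem]{Notation}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title[Strongly outer cocycle actions]{Classification of strongly outer cocycle actions without the UCT}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify amenable, strongly outer cocycle actions of an arbitrary countable group $G$ on unital, separable, simple, nuclear, $\CZ$-stable, finite \cstar-algebras by $KK^G$-theory and traces. This removes both the UCT and the Haagerup property from a recent theorem of Gardella, and extends it to cocycle actions. The main new tool is an Eilenberg swindle, which shows that the $KK^G$-class of a cocycle morphism into a uniform tracial completion depends only on its effect on traces.

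As an application, we determine when a strongly outer cocycle action of an amenable group on such an algebra can be perturbed to a genuine action. On strongly self-absorbing \cstar-algebras, we find obstructions in all positive even degrees of group cohomology. For instance, the strongly outer cocycle actions of $\IZ^d$ on the Jiang--Su algebra, up to cocycle conjugacy, are parametrized by a torus of dimension $2^{d-1}-1$.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Szab\'o proved in \cite{Sz3} that a countable torsion-free abelian group has only one strongly outer action, up to very strong cocycle conjugacy, on each strongly self-absorbing \cstar-algebra in the UCT class. That paper leaves two problems. The first is the conjecture that uniqueness holds for all torsion-free amenable groups and all strongly self-absorbing \cstar-algebras. The second, raised in its final remark, is to decide which cocycle actions on these algebras are cocycle conjugate to genuine actions.

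Uniqueness up to cocycle conjugacy is now known. It was shown for a class of elementary amenable groups in \cite{Sz19}, in the purely infinite case by the dynamical Kirchberg--Phillips theorem of Gabe--Szab\'o \cite{GS2}, and very recently in the finite case by Gardella \cite{Gar}. Gardella also classifies amenable, strongly outer actions on unital, separable, simple, nuclear, $\CZ$-stable, finite \cstar-algebras. His classification theorem \cite[Theorem A]{Gar} has two hypotheses with no counterpart in \cite{GS2}: the algebras satisfy the UCT, and the group has the Haagerup property. Here we remove both, allow cocycle actions, and use the result to solve the second problem for strongly outer cocycle actions of amenable groups on finite algebras.

Let $j_B:B\to\CM_B$ be the canonical map into the uniform tracial completion. In the situation below, every equivariant continuous affine map $h:T(B)\to T(A)$ is induced by a unital cocycle morphism $A\to\CM_B$. We prove that the class of this morphism depends only on $h$, and denote it by $[h]\in KK^G(A,\CM_B)$. The main result reads as follows.

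\begin{thmi}\label{A}
Let $G$ be a countable group. Let $A$ and $B$ be unital, separable, simple, nuclear, $\CZ$-stable, finite \cstar-algebras with amenable, strongly outer cocycle actions of $G$. These are cocycle conjugate if and only if there are an equivariant affine homeomorphism $h:T(B)\to T(A)$ and an invertible $\kappa\in KK^G(A,B)$ with
\[
\kappa_*[1_A]=[1_B]\in K_0(B)\quad\text{and}\quad [j_B]\circ\kappa=[h].
\]
\end{thmi}

Gardella defines the analogue of $[h]$ over an auxiliary enlargement of $\CM_B$. He notes that the UCT enters his proof only to show that this class is independent of choices, and that compatibility with one particular choice already yields a cocycle conjugacy. Our independence result, Theorem \ref{thm:class}, needs no hypothesis on the group and no UCT. For the trivial group, Theorem \ref{A} is a form of Schafhauser's UCT-free conjecture \cite[Conjecture D]{Sch2} with a modified compatibility condition, of the kind requested there. The groups to which Theorem \ref{A} applies are precisely the exact ones; see Example \ref{ex:exact}.

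If a morphism is given, then invertibility can be tested on finite subgroups. For genuine actions of groups with the Haagerup property, the next result is due to Gardella \cite{Gar}, and for the trivial group to Schafhauser \cite{Sch2}.

\begin{thmi}\label{B}
Let $G,A,B$ be as in Theorem \ref{A}. Suppose that a unital cocycle morphism $A\to B$ is bijective on traces and is a $KK^H$-equivalence for every finite subgroup $H\subset G$. Then it is approximately unitarily equivalent to a cocycle conjugacy. In particular, $A$ absorbs the Bernoulli shift on $\CZ^{\otimes G}$.
\end{thmi}

In many cases the compatibility condition is a numerical one. For an invariant trace $\tau$, write $\hat\tau$ for the map induced by the dual trace on the $K_0$-group of the twisted crossed product.

\begin{thmi}\label{C}
Let $G,A,B$ be as in Theorem \ref{A}, with $G$ amenable and all traces on $B$ invariant.
\begin{enumerate}
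\item If $A$ satisfies the UCT, then $[j_B]\circ\kappa=[h]$ holds if and only if $\hat\tau\circ(\kappa\rtimes G)_*=\widehat{h(\tau)}$ on $K_0(A\rtimes G)$ for all $\tau\in T(B)$.
\item The cocycle action on $B$ is exterior equivalent to a genuine action if and only if $[1_B]$ lifts to some $x\in KK^G(\IC,B)$ such that, for all $\tau\in T(B)$, the map $\hat\tau\circ(x\rtimes G)_*$ is the canonical trace on $K_0(\cstar(G))$.
\end{enumerate}
\end{thmi}

We then return to the setting of \cite{Sz3}. Let $\CD$ be a finite strongly self-absorbing \cstar-algebra. Call a cocycle action on $\CD$ \emph{orientable} if $[1_\CD]$ lifts to $KK^G(\IC,\CD)$; genuine actions are orientable. Consider the group
\[
\sH(G)=1+\prod_{k\geq1}H^{2k}(G;\IR)
\]
under the cup product. Let $\sH_\CD(G)$ be the subgroup of Chern characters of those classes in $RK^0(BG;\CD)$ that restrict to $[1_\CD]$ at a point.

\begin{thmi}\label{D}
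Let $G$ be a countable torsion-free amenable group. The cocycle conjugacy classes of orientable, strongly outer cocycle actions of $G$ on $\CD$ are in bijection with $\sH(G)/\sH_\CD(G)$. The genuine actions belong to the neutral class.

Orientability is automatic if $\CD$ is the universal UHF algebra $\CQ$, and also if $G=\IZ^d$ and $\CD$ satisfies the UCT. In particular, the strongly outer cocycle actions of $G$ on $\CQ$ are classified by $\prod_{k\geq1}H^{2k}(G;\IR/\IQ)$, and those of $\IZ^d$ on $\CZ$ by a torus of dimension $2^{d-1}-1$.
\end{thmi}

Cocycle actions of $\IZ^2$ on $\CZ$ and on UHF algebras were classified by Matui--Sato \cite{MS}. For $\IZ^d$, obstructions beyond degree two first appear when $d=4$.

The architecture of the proof is the trace-kernel method of \cite{Sch1,CGSTW,Sch2}, which was made equivariant in \cite{Gar}. For genuine actions, the results of sections 2 and 4 and Theorem \ref{thm:existence} have close counterparts in \cite{Gar}. We prove them from scratch, since we need cocycle actions, arbitrary groups and non-simple algebras; no result of \cite{Gar} is used. Section 3 contains the swindle. Theorems \ref{A} and \ref{B} are proved in section 5, Theorem \ref{C} in section 6, and Theorem \ref{D} in section 7. Remark \ref{rem:open} lists what remains unproved.

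\section{Preliminaries}

\begin{nota}
Throughout, $G$ is a countable discrete group, and traces are tracial states.
\begin{itemize}[leftmargin=*]
\item A \emph{$G$-algebra} is a \cstar-algebra $A$ with a cocycle action $(\alpha,\mathfrak u)$. The automorphisms of a $G$-algebra named $B$ are called $\beta_g$. A \emph{$G$-subalgebra} is an invariant \cstar-subalgebra of which the $\mathfrak u_{g,k}$ are multipliers.
\item $A[G]=\bigoplus_gA\lambda_g$ is the algebraic twisted crossed product, with unitaries $\lambda_g$ satisfying $\lambda_ga=\alpha_g(a)\lambda_g$ and $\lambda_g\lambda_k=\mathfrak u_{g,k}\lambda_{gk}$. Norms and limits are taken degreewise. Every $G$-graded $*$-algebra that has a unital \cstar-algebra in degree $1$ and a unitary in each degree is of this form.
\item A \emph{morphism} $\phi:A\to B$ is a degree-preserving $*$-homomorphism $A[G]\to B[G]$. Via $\phi(\lambda_g)=u_g\lambda_g$, unital morphisms are the unital cocycle morphisms of \cite{Sz21}, and isomorphisms are the cocycle conjugacies. (Approximate) unitary equivalence refers to conjugation by unitaries of $B$.
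\end{itemize}
\end{nota}

\begin{defi}
Let $A$ be a unital $G$-algebra.
\begin{enumerate}
\item $A$ is \emph{amenable} if there is a net of finitely supported $\zeta\in\ell^2(G,A)$ with $\langle\zeta,\zeta\rangle=1$ such that $\|a\zeta-\zeta a\|\to0$ and $\|\tilde\alpha_g\zeta-\zeta\|\to0$ for all $a\in A$ and $g\in G$. Here $(\tilde\alpha_g\zeta)(k)=\alpha_g(\zeta(g^{-1}k))$. For genuine actions this is the usual notion \cite[Theorem 3.2]{OS}, and it is automatic if $G$ is amenable.
\item $A$ is \emph{strongly outer} if, for each $g\neq1$ and each $\alpha_g$-invariant trace $\tau$, the extension of $\alpha_g$ to $\pi_\tau(A)''$ is outer.
\item $A$ is \emph{admissible} if it is separable, nuclear, $\CZ$-stable, amenable and strongly outer, and each of its non-zero quotients has a trace.
\end{enumerate}
\end{defi}

Thus Theorem \ref{A} concerns the simple admissible $G$-algebras. We write $\CB=\CZ^{\otimes G}$ for the Bernoulli shift. Every $A\otimes\CB$ is strongly outer, because each $g\neq1$ moves a central sequence of $\CB$ by a fixed positive distance in $2$-norm.

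\begin{nota}
Let $B$ be a unital separable $G$-algebra with $T(B)\neq\emptyset$. Put $\|b\|_\tau=\tau(b^*b)^{1/2}$ and $\un b=\sup_\tau\|b\|_\tau$. Let $\iota:B\to B_\infty=\ell^\infty(B)/c_0(B)$ be the constant embedding. The trace-kernel extension is
\[
0\longrightarrow J_B\longrightarrow B_\infty\stackrel q\longrightarrow B^\infty\longrightarrow0,
\]
where $J=J_B$ consists of the $\un\cdot$-null sequences. The bounded $\un\cdot$-Cauchy sequences form the subalgebra $\CM_B\subset B^\infty$. A \emph{limit trace} is a trace $(b_n)\mapsto\lim_\omega\tau_n(b_n)$, with $\omega$ a free ultrafilter. A unital morphism $\phi$ from $A$ to one of $B,\CM_B,B_\infty,B^\infty$ \emph{induces} $h:T(B)\to T(A)$ if $\tau\circ\phi|_A=h(\tau|_B)$ for all limit traces $\tau$. Each $r:\IN\to\IN$ with $r(n)\to\infty$ gives reindexing endomorphisms $r^*$ of $B_\infty$ and $B^\infty$, which fix $B$ and $\CM_B$, respectively.

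By a \emph{diagonal argument} we mean Kirchberg's $\eps$-test: countably many conditions on bounded elements can be met exactly once every finite set of them can be met approximately. It shows that the unit ball of $B^\infty$ is $\un\cdot$-complete. Applied to quasicentral, approximately invariant approximate units, it provides for each separable $G$-subalgebra $D\subset B_\infty$ a $G$-fixed positive contraction $e\in J\cap D'$ with $(1-e)(D\cap J)=0$. We call $e$ a \emph{local unit} for $D$.
\end{nota}

We need the following non-equivariant results.

\begin{theorem}\label{thm:known}
Let $B$ be admissible.
\begin{enumerate}
\item\label{comparison} \textup{(\cite{Ror,Haa,Jiang})} If $a,b\in B_+$ and $\sup_\tau d_\tau(a)<\inf_\tau d_\tau(b)$, then $a\precsim b$. Full projections over $B$ with the same $K_0$-class are equivalent.
\item\label{exp} \textup{(\cite[Proposition 2.1]{CETW})} For a separable \cstar-subalgebra $S\subset B^\infty$, each unitary in $B^\infty\cap S'$ equals $e^{ic}$ for a self-adjoint $c\in B^\infty\cap S'$ with $\|c\|\leq\pi$.
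\item\label{CETW} \textup{(\cite[Theorem A]{CETW})} If $A$ is a unital, separable, nuclear \cstar-algebra, then every continuous affine map $T(B)\to T(A)$ is induced by a unital $*$-homomorphism $A\to B^\infty$. Two unital $*$-homomorphisms $A\to B^\infty$ that agree on limit traces are unitarily equivalent.
\item\label{rr0} \textup{(\cite{ET}, \cite[Section 7]{TC})} $\CM_B$ has real rank zero. Its projections satisfy $p\precsim p'$ whenever $\tau(p)\leq\tau(p')$ for all $\tau\in T(B)$, and the traces identify $K_0(\CM_B)$ with $\Aff T(B)$.
\end{enumerate}
\end{theorem}

Regarding \ref{comparison}, note that a positive element on which no trace vanishes is full, since quotients have traces. By \ref{exp}, unitaries lift from $B^\infty$ to $B_\infty$. By $\CZ$-stability, $B^\infty\cap S'$ contains unital copies of all matrix algebras.

\begin{rem}\label{rem:KK}
Every $G$-algebra becomes isomorphic to a genuine action after tensoring with $\CK$ \cite{PR}. This defines $KK^G$ for separable $G$-algebras, as a functor for morphisms \cite[Section 6]{Sz21}. We write Kasparov products as compositions. For non-separable $E$, we let $KK^G(A,E)$ be the direct limit over the separable $G$-subalgebras of $E$.

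Let $A$ and $I$ be separable, with $A$ unital. For a countably generated Hilbert module $\CE=p\,\ell^2(I)$, the graded algebras
\[
\IL(\CE)=p\,M(I\otimes\CK)[G]\,p\quad\text{and}\quad\IK(\CE)=p\,(I\otimes\CK)[G]\,p
\]
act on $\CE[G]=\bigoplus_g\CE\lambda_g$, whose $I[G]$-valued inner product we write as $\xi^*\eta$. A \emph{representation} of $A$ on $\CE$ is a degree-preserving $*$-homomorphism $\pi:A[G]\to\IL(\CE)$, and $\equiv$ denotes congruence modulo $\IK(\CE)$. For genuine actions, a unital representation is the same as an equivariant bimodule structure, via $g\cdot\xi=\pi(\lambda_g)\xi\lambda_g^*$. Hence Kasparov's cycles \cite{Kas} are given by the non-equivariant axioms, with $A[G]$ in place of $A$ and an operator of degree $1$. By amplification and compression, this description is insensitive to stabilization, so it covers cocycle actions. We use four standard facts.
\begin{enumerate}[label=\textup{(K\arabic*)}]
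\item\label{K1} Morphisms $\phi,\psi:A\to E$ that agree modulo an invariant ideal $I$ define a class $[\phi,\psi]\in KK^G(A,I)$, and every class arises in this way from $E=M(I\otimes\CK)$. The class is natural, homotopy invariant, additive for orthogonal sums, and unchanged if both maps are conjugated by one isometry. One has $[\phi,\psi]+[\psi,\psi']=[\phi,\psi']$, and $[\ad(w)\circ\phi,\phi]=0$ for unitaries $w\in1+I$. Consequently
\begin{equation}\label{eq:zero}
[\ad(we^{ic})\circ\phi,\phi]=0
\end{equation}
whenever, in addition, $c=c^*\in E$ commutes with $\phi(A[G])$ modulo $I$.
\item\label{K2} An even or odd cycle with class zero becomes operator homotopic to a degenerate cycle after a degenerate cycle is added \cite{Sk,BS}, \cite[Proposition 3.8]{Ech}. If the given representation is unital, all representations can be taken unital.
\item\label{K3} Equivariantly semisplit extensions induce six-term exact sequences \cite{BS}, and inclusions of full invariant corners are $KK^G$-equivalences.
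\item\label{K4} If a closed submodule $\CE_0\subset\CE$ is invariant under the data of a cycle and all error terms lie in $\IK(\CE_0)$, then restricting to $\CE_0$ preserves the class. A homotopy is given by $\{f\in C([0,1],\CE):f(0)\in\CE_0\}$.
\end{enumerate}
\end{rem}

A class is a \emph{weak equivalence} if it is invertible in $KK^H$ for all finite $H\subset G$. Let $\CL\subset KK^G$ be the localizing subcategory generated by $C_0(G)$.

\begin{theorem}[see {\cite[Sections 4, 6, 8, 9]{MN}} and \cite{HK,Tu}]\label{thm:BC}
Let $x$ be a weak equivalence.
\begin{enumerate}
\item\label{Dirac} There is a weak equivalence $\mathsf D\in KK^G(\mathsf P,\IC)$, where $\mathsf P$ lies in the localizing subcategory generated by the algebras $C_0(G/H)$ with $H$ finite. The class $1_{\mathsf P}\otimes x$ is invertible.
\item\label{Tu} If $Y$ is a compact metrizable amenable $G$-space, then $x\otimes1_{C(Y)}$ is invertible. In particular, $x$ is invertible if $G$ is amenable.
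\item\label{cell} For every separable $G$-algebra $X$, there are $L\in\CL$ and a class in $KK^G(L,X)$ inducing an isomorphism $K_*(L)\cong K_*(X)$.
\end{enumerate}
\end{theorem}

\begin{lemma}[cf.\ {\cite[Theorem 4.3]{Gabe}, \cite[Theorem 4.10]{Sz21}}]\label{lem:repar}
Let $A$ be separable and $B$ admissible. Suppose that a unital morphism $\phi$ from $A$ to $B_\infty$ (or $B^\infty$) is unitarily equivalent to $r^*\phi$ for every $r$. Then it is unitarily equivalent to a morphism into $B$ (respectively $\CM_B$).
\end{lemma}
\begin{proof}
Represent $\phi$ by maps $\phi_n$. Given a finite subset of $A[G]$ and $\eps>0$, the maps $\phi_m$ and $\phi_n$ are unitarily equivalent up to $\eps$ on this set for all large $m,n$, in the relevant norm; otherwise some $r$ would violate the hypothesis. Telescoping gives indices $r(n)$ and unitaries $v_n\in B$ such that $\ad(v_n)\circ\phi_{r(n)}$ is Cauchy on a dense set. Then $\ad(v)\circ r^*\phi$ is the desired morphism.
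\end{proof}

\section{Morphisms into uniform tracial completions}

We first derive a Rokhlin property from amenability and strong outerness. Central amenability weights like the following were introduced, in tracial form, in \cite{Gar2}.

\begin{lemma}\label{lem:weights}
Let $A$ be a unital, separable, amenable $G$-algebra with traces. Then $G\curvearrowright T(A)$ is amenable. For every non-empty compact metrizable convex set $Y$ with an affine $G$-action, there is an equivariant unital $*$-homomorphism $C(Y)\to A_\infty\cap A'$.
\end{lemma}
\begin{proof}
Let $(\zeta_n)$ witness amenability. The maps $T(A)\to\Prob(G)$, $\tau\mapsto(\tau(\zeta_n(k)^*\zeta_n(k)))_k$, are continuous and uniformly asymptotically equivariant. Now fix $y_0\in Y$. Then
\[
f\mapsto\Big(\sum_kf(ky_0)\zeta_n(k)^*\zeta_n(k)\Big)_n
\]
is an equivariant unital positive map $C(Y)\to A_\infty\cap A'$. By reindexing, we find $m$ such maps with pairwise commuting ranges. Their average sends any two contractions to elements that commute up to $2/m$. A diagonal argument gives such a map into a commutative invariant subalgebra $C(Z)$. Its dual $Z\to\Prob(Y)$, followed by the barycenter map, induces the required $*$-homomorphism.
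\end{proof}

For the rest of the section, $B$ is admissible.

\begin{lemma}\label{lem:symmetry}
There is a self-adjoint unitary $x\in B^\infty\cap B'$ with $\tau(bx)=0=\tau(bx\beta_g(x))$ for all $b\in B$, all $g\neq1$ and all limit traces $\tau$.
\end{lemma}
\begin{proof}
Fix a finite set $F\subset B$ of contractions, a finite set $K\subset G\setminus\{1\}$ and $\eps>0$. For a finite family $\mathbf f=(f_j)$ of pairwise orthogonal positive contractions in $B$, consider the continuous affine function
\[
\Delta_{\mathbf f}(\tau)=\tau\Big(1-\sum_jf_j^2\Big)+\sum_{b\in F}\sum_j\|[f_j,b]\|_\tau^2+\sum_{g\in K}\sum_j\|f_j\beta_g(f_j)\|_\tau^2.
\]

\textbf{Step 1:} We show that $\inf_{\mathbf f}\Delta_{\mathbf f}(\tau)=0$ for each $\tau\in T(B)$, by Popa's local quantization argument \cite{Popa}. Replace $\tau$ by a convex combination of all its translates with strictly positive weights. Then every $\beta_g$ extends to $W=\pi_\tau(B)''$. By Kaplansky density and functional calculus, it suffices to find a suitable partition of unity by projections in $W$.

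By Connes' theorem, $W$ is the tensor product of its center with the hyperfinite II$_1$ factor $\CR$. So there is a matrix subfactor $N$ such that each $b\in F$ is as close as we like in $\|\cdot\|_\tau$ to some $b'\in N\vee Z(W)$. Every partition in $P=N'\cap W$ then satisfies $\sum_j\|[f_j,b]\|_\tau^2\leq4\|b-b'\|_\tau^2$.

Let $\gamma=\beta_g$ with $g\in K$, and let $f\in P$ be a projection. We claim that no non-zero $a\in fW\gamma(f)$ satisfies $ya=a\gamma(y)$ for all $y\in fPf$. Otherwise, take partial isometries $v_0=f,v_1,\dots$ in $P$ with $v_i^*v_i\leq f$ whose ranges add up to the central support of $f$. Then $a'=\sum_iv_ia\gamma(v_i^*)\neq0$ satisfies the identity for all $y\in P$. For matrix units $e_{kl}$ of $N$, the elements $\sum_ie_{ik}a'\gamma(e_{li})$ satisfy it for all $y\in W$, and one of them is non-zero. By polar decomposition, $\gamma$ is inner on $zW$ for some non-zero invariant central projection $z$. The normalization of $\tau(z\,\cdot\,)$ then contradicts strong outerness.

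Put $y=f\gamma(f)$. By the claim, the element of least $2$-norm in the closed convex hull of $\{uy\gamma(u)^*:u\in U(fPf)\}$ is zero. Hence some $u$ with finite spectrum satisfies $\|uy\gamma(u)^*-y\|_\tau\geq\|y\|_\tau$. If $f_l$ are its spectral projections, then $y'=\sum_lf_l\gamma(f_l)$ is the orthogonal projection of $y$ onto a space of vectors fixed by $u(\cdot)\gamma(u)^*$. Thus $\|y\|_\tau\leq2\|y-y'\|_\tau$, and
\[
\sum_l\|f_l\gamma(f_l)\|_\tau^2\leq\tfrac34\|f\gamma(f)\|_\tau^2.
\]
Refining a partition never increases these sums, for any $g$. Iteration proves Step 1.

\textbf{Step 2:} By the Hahn--Banach theorem, there are families $\mathbf f_i=(f_{ij})_j$, $i\leq n$, with $\frac1n\sum_i\Delta_{\mathbf f_i}<\eps$ on $T(B)$. Let $p_i$ be the diagonal projections of a unital copy of $M_n$ in $B^\infty\cap B'$, and enumerate the orthogonal elements $p_if_{ij}$ as $d_1,\dots,d_m$. Successively choose $m$ unital copies of $M_2$ in $B^\infty\cap B'$, each commuting with all translates of $M_n$ and of the previous copies. Let $w_k,w_k'$ be anticommuting self-adjoint unitaries in the $k$-th copy.

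Then $x=\sum_kd_kw_k$ is a self-adjoint contraction. Let $\tau$ be a limit trace, so that $\tau(p_ib)=\tau(b)/n$ for $b\in B$. We get $\tau(1-x^2)<\eps$. Conjugation by $w_k'$ shows that $\tau(bx)=0$, and that the mixed terms vanish in the following two computations. For $b\in F$ and $g\in K$,
\[
\|[x,b]\|_\tau^2=\sum_k\|[d_k,b]\|_\tau^2<\eps,
\]
\[
|\tau(bx\beta_g(x))|^2=\Big|\tau\Big(b\sum_kd_k\beta_g(d_k)w_k\beta_g(w_k)\Big)\Big|^2\leq\sum_k\|d_k\beta_g(d_k)\|_\tau^2<\eps.
\]
A diagonal argument completes the proof.
\end{proof}

Let $L^\infty$ be the von Neumann algebra generated by independent exponential random variables $(\mathsf x_g)_{g\in G}$ of mean one, with expectation $\mathbb E$ and the action $g\cdot\mathsf x_k=\mathsf x_{gk}$. Gaussian limits were used to gain uniformity in the trace in \cite{OAI,Gar2}, and they serve the same purpose here.

\begin{lemma}\label{lem:Bernoulli}
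Let $S\subset B^\infty$ be a separable $G$-subalgebra containing the image of $B$. There is an equivariant unital embedding $L^\infty\subset B^\infty\cap S'$ with $\tau(sf)=\tau(s)\mathbb E(f)$ for all $s\in S$, $f\in L^\infty$ and limit traces $\tau$.
\end{lemma}
\begin{proof}
Reindexing Lemma \ref{lem:symmetry} gives self-adjoint unitaries $x_1,x_2,\dots$ with the following property. Each $x_l$ commutes with the $G$-algebra $S_l$ generated by $S,x_1,\dots,x_{l-1}$, and
\[
\tau(s\beta_g(x_l))=0,\qquad\tau(s\beta_g(x_l)\beta_k(x_l))=\delta_{g,k}\tau(s)\qquad(s\in S_l).
\]
Put $U_n=\exp(in^{-1/2}\sum_{l\leq n}x_l)$. A word $\prod_j\beta_{g_j}(U_n)^{\epsilon_j}$ with $\epsilon_j=\pm1$ equals $W_1\cdots W_n$, where $W_l=\prod_j\exp(in^{-1/2}\epsilon_j\beta_{g_j}(x_l))$. With $v=\sum_g(\sum_{g_j=g}\epsilon_j)^2$, Taylor expansion gives
\[
\tau(sW_l)=\Big(1-\frac v{2n}\Big)\tau(s)+O(\|s\|n^{-3/2})\qquad(s\in S_l),
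\]
uniformly in $\tau$. Hence $\tau(sW_1\cdots W_n)\to e^{-v/2}\tau(s)$ uniformly for each $s\in S$.

A diagonal argument yields a unitary $U\in B^\infty\cap S'$ having exactly these limiting moments. Group commutators of its translates have value $1$ under all limit traces, so the translates commute. They are independent of each other and of $S$, and distributed like $e^{iN}$ for a standard Gaussian $N$. By completeness, the resulting map on $C(\IT^G)$ extends to bounded measurable functions. Their common distribution has no atoms, so this algebra is equivariantly isomorphic to $L^\infty$.
\end{proof}

\begin{prop}\label{prop:Rokhlin}
Let $S$ be as above, $K\subset G$ finite and $\eps>0$. There is a finitely supported partition of unity $(p_k)_{k\in G}$ by projections in a commutative invariant subalgebra of $B^\infty\cap S'$ such that the projections $z_g=\sum_k\beta_g(p_k)p_{gk}$ satisfy $\tau(z_g)\geq1-\eps$ for all $g\in K$ and all limit traces $\tau$.
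\end{prop}
\begin{proof}
We use the classical coupling by exponential clocks. For a finitely supported $\mu\in\Prob(G)$, let $P_k(\mu)\in L^\infty$ be the indicator of the event that $l\mapsto\mathsf x_l/\mu(l)$ is minimal at $k$. Both $P_k(\mu)$ and $P_k(\mu')$ occur if $\mathsf x_k/(\mu\wedge\mu')(k)<\mathsf x_l/(\mu\vee\mu')(l)$ for all $l\neq k$. Therefore
\begin{equation}\label{eq:clock}
\sum_k\mathbb E\big(P_k(\mu)P_k(\mu')\big)\geq\frac{\|\mu\wedge\mu'\|_1}{\|\mu\vee\mu'\|_1}\geq1-\|\mu-\mu'\|_1.
\end{equation}
Let $Y=T(B)$. Choose a continuous $m:Y\to\Prob(G)$, supported in a fixed finite set, with $\|g\,m(y)-m(gy)\|_1\leq\eps$ for $g\in K$. Lemma \ref{lem:weights}, reindexing and Lemma \ref{lem:Bernoulli} give an equivariant unital $*$-homomorphism $C(Y,L^\infty)\to B^\infty\cap S'$ under which each limit trace becomes the product of a measure on $Y$ with $\mathbb E$. By completeness, it extends to the bounded $\|\cdot\|_2$-continuous functions $Y\to L^\infty$. By \eqref{eq:clock}, the functions $p_k(y)=P_k(m(y))$ are of this kind and have the required property.
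\end{proof}

\begin{theorem}\label{thm:tracial}
Let $A$ be a unital, separable, nuclear $G$-algebra.
\begin{enumerate}
\item\label{t1} Unital morphisms $\theta_0,\theta_1:A\to B^\infty$ that agree on limit traces are unitarily equivalent.
\item\label{t2} Every unitary in $B^\infty$ commuting with $\theta_0(A[G])$ equals $e^{ic}$ for a self-adjoint $c$ in this commutant with $\|c\|\leq\pi$.
\item\label{t3} Every equivariant continuous affine map $h:T(B)\to T(A)$ is induced by a unital morphism $A\to\CM_B$.
\end{enumerate}
\end{theorem}
\begin{proof}
We apply Proposition \ref{prop:Rokhlin}, each time with $S$ containing the coefficients of all elements involved.

\ref{t1}: By \ref{thm:known}\ref{CETW}, there is a unitary $v$ with $v\theta_0(a)=\theta_1(a)v$ for $a\in A$. The unitaries $v_k=\theta_1(\lambda_k)v\theta_0(\lambda_k)^*$ have the same property. As $\mathfrak u_{g,k}\in A$, they satisfy $\theta_1(\lambda_g)v_k\theta_0(\lambda_g)^*=v_{gk}$. Hence the unitary $v'=\sum_kp_kv_k$ intertwines the two maps on $A$, and $z_g\theta_1(\lambda_g)v'\theta_0(\lambda_g)^*=z_gv'$. Conclude by a diagonal argument.

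\ref{t2}: By \ref{thm:known}\ref{exp}, the unitary has such a logarithm $c$ commuting with $\theta_0(A)$. Then $\sum_kp_k\theta_0(\lambda_k)c\,\theta_0(\lambda_k)^*$ is another one, and it approximately commutes with $\theta_0(\lambda_g)$ for $g\in K$. Conclude as before.

\ref{t3}: Let $\vartheta:A\to B^\infty$ be a unital $*$-homomorphism inducing $h$. For $a\in A\lambda_g$, define
\[
\theta(a)=\sum_kp_{gk}\,\lambda_{gk}\,\vartheta(\lambda_{gk}^*a\lambda_k)\,\lambda_k^*\,p_k\in B^\infty\lambda_g.
\]
This map is unital, $*$-preserving and degreewise contractive, and $\theta(a)\theta(a')=z_g\theta(aa')$. On $A$ it equals $\sum_kp_k\beta_k\vartheta\alpha_k^{-1}$. Since $h$ is equivariant, each $\beta_k\vartheta\alpha_k^{-1}$ is conjugate to $\vartheta$ by a unitary, which we may put into $S$. So $\theta|_A$ induces $h$. A diagonal argument gives a morphism inducing $h$, to which \ref{t1} and Lemma \ref{lem:repar} apply.
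\end{proof}

\section{The $KK$-class of a map on traces}

Let $B$ be admissible. The swindle takes place in a uniform version of Breuer's ideal of compact operators in a semifinite von Neumann algebra \cite{Br}.

Represent $\CM_B$ on the direct sum of the GNS spaces of all $\tau\in T(B)$. Let $\CN$ be the set of bounded matrices $x=(x_{ij})_{i,j\geq0}$ over $\CM_B$ such that, for each $j$, the series $\sum_i\|x_{ij}\|_\tau^2$ and $\sum_i\|x_{ji}\|_\tau^2$ converge uniformly in $\tau$.

This is a \cstar-algebra. Indeed, give a column $\xi$ the norm $\sup_\tau(\sum_i\|\xi_i\|_\tau^2)^{1/2}$. It is dominated by the operator norm, so $\CN$ is closed, and bounded matrices act continuously for it. Each column of $y\in\CN$ is the limit of its truncations. So for $x\in\CN$, each column of $xy$ is a bounded limit of finite right $\CM_B$-linear combinations of columns of $x$. It therefore has entries in $\CM_B$ and satisfies the summability condition. Rows are handled by taking adjoints.

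With the entrywise action, $\CN$ is a $G$-algebra. It contains the bounded diagonal matrices, the matrix units $e_{ij}$ and the unilateral shift. Let $\CI\subset\CN$ be the closed ideal generated by $e_{00}$. Every separable $G$-subalgebra of $\CI$ is contained in one in which $e_{00}$ is full. By \ref{K3}, the corner embedding thus induces isomorphisms
\begin{equation}\label{eq:corner}
KK^G(S,\CM_B)\cong KK^G(S,\CI)\qquad(S\text{ separable}).
\end{equation}

\begin{lemma}\label{lem:Breuer}
If $(x_n)$ is a bounded sequence in $\CM_B$ with $\sum_n\un{x_n}<\infty$, then $\diag(x_0,x_1,\dots)\in\CI$.
\end{lemma}
\begin{proof}
Let $\eps>0$. By real rank zero, the hereditary subalgebra generated by $(|x_n|-\eps)_+$ contains a projection $p_n$ with $\|x_n-x_np_n\|\leq2\eps$. We have $\tau(p_n)\leq\eps^{-2}\un{x_n}^2$, so $\sum_{n\geq N}\sup_\tau\tau(p_n)\leq1$ for some $N$. Using \ref{thm:known}\ref{rr0} inductively, choose partial isometries $(r_n)_{n\geq N}$ with orthogonal ranges and $r_n^*r_n=p_n$. The row $r=\sum_{n\geq N}r_ne_{0n}$ belongs to $\CN$. Hence $\diag(0,\dots,0,p_N,p_{N+1},\dots)=r^*e_{00}r\in\CI$. It follows that $\diag(x_np_n)\in\CI$, and $\eps$ was arbitrary.
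\end{proof}

A unital morphism $A\to\CM_B$ is $\un\cdot$-contractive, so it extends to $\CM_A$.

\begin{theorem}\label{thm:class}
Let $A$ be a unital, separable, nuclear $G$-algebra and $B$ admissible. If unital morphisms $\theta,\theta':A\to\CM_B$ induce the same map on traces, then $[\theta]=[\theta']$ in $KK^G(A,\CM_B)$. More generally, their extensions have the same class in $KK^G(S,\CM_B)$ for every separable unital $G$-subalgebra $S\subset\CM_A$.
\end{theorem}
\begin{proof}
By \ref{thm:tracial}\ref{t1}, there are unitaries $v_n\in B$ such that $\theta_n=\ad(v_n)\circ\theta$ converges to $\theta'$ pointwise in $\un\cdot$ on $A[G]$, and hence on $S[G]$. For every $r$, the unitary $(v_{r(n)}v_n^*)_n\in B^\infty$ commutes with $\theta'(A[G])$. By \ref{thm:tracial}\ref{t2}, it has a logarithm of norm at most $\pi$ that commutes with $\theta'(A[G])$, and hence with $\theta'(S[G])$.

As $r$ is arbitrary, the following holds for any finite subset of $S[G]$ and any $\eps>0$. For all large $m,n$, the unitary $v_mv_n^*$ is $\eps$-close to some $e^{ic}$, where $c=c^*\in B$ has norm at most $\pi$ and $\eps$-commutes with the image of that subset under $\theta'$; both estimates are in $\un\cdot$. After passing to a subsequence, we therefore have self-adjoint $c_n\in B$ with $\|c_n\|\leq\pi$ such that the three series
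\[
\sum_n\un{\theta_n(a)-\theta'(a)},\quad\sum_n\un{[c_n,\theta'(a)]},\quad\sum_n\un{v_{n+1}v_n^*-e^{ic_n}}
\]
converge for all $a$ in a norm-dense set of homogeneous elements of $S[G]$.

Consider the morphisms $S\to\CN$ given by
\[
\Pi=\diag(\theta_0,\theta_1,\dots),\quad\Pi^+=\diag(\theta_1,\theta_2,\dots),\quad\Pi'=\diag(\theta',\theta',\dots),
\]
and put $c=\diag(c_n)$. By Lemma \ref{lem:Breuer}, the three morphisms agree modulo $\CI$, the element $c$ commutes with them modulo $\CI$, and $\diag(v_{n+1}v_n^*)=we^{ic}$ with $w\in1+\CI$. This unitary conjugates $\Pi$ to $\Pi^+$. So \eqref{eq:zero} gives $[\Pi^+,\Pi]=0$, that is, $[\Pi,\Pi']=[\Pi^+,\Pi']$.

On the other hand, splitting off the first entry and conjugating by the shift gives
\[
[\Pi,\Pi']=[\theta_0]-[\theta']+[\Pi^+,\Pi']
\]
under the identification \eqref{eq:corner}. Hence $[\theta]=[\theta_0]=[\theta']$.
\end{proof}

\begin{defi}
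For an equivariant continuous affine map $h:T(B)\to T(A)$, let $[h]\in KK^G(A,\CM_B)$ be the class of any unital morphism $\theta$ inducing $h$. For separable $X$, let $h_*:KK^G(X,\CM_A)\to KK^G(X,\CM_B)$ be induced by the extension of $\theta$. Call $\kappa\in KK^G(A,B)$ \emph{compatible} with $h$ if $\kappa_*[1_A]=[1_B]$ and $[j_B]\circ\kappa=[h]$.
\end{defi}

\begin{cor}\label{cor:functor}
Let $A$ and $B$ be admissible. The map $h_*$ depends functorially on $h$, so it is an isomorphism if $h$ is a homeomorphism. Moreover, $K_1(\CM_B)=0$.
\end{cor}
\begin{proof}
The first assertion is immediate from Theorems \ref{thm:tracial} and \ref{thm:class}. For the second, take $G$ trivial. After replacing $B$ by $M_n(B)$, it suffices to consider a unitary $u\in\CM_B$. Let $v\in\CM_\CZ=\CR$ be a Haar unitary. Then $u\otimes v$ and $1\otimes v$ are Haar unitaries for all traces of $B\otimes\CZ$. Theorem \ref{thm:class} for $C(\IT)$ gives $[u\otimes1]=0$ in $K_1(\CM_{B\otimes\CZ})$. By the first assertion, $[u]=0$.
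\end{proof}

\section{Lifting along the trace-kernel extension}

In this section, $A$ is a unital, separable, nuclear, amenable $G$-algebra and $B$ is admissible. We fix a unital morphism $\theta:A\to B^\infty$ that is \emph{full}, meaning that $\inf_\tau\tau(\theta(a))>0$ for every non-zero $a\in A_+$, where $\tau$ runs over the limit traces.

Let $D\subset B_\infty$ be a separable $G$-subalgebra containing $B$ such that $\theta$ maps into $q(D)$. Put $I=D\cap J$, and choose a degree-preserving linear lift $\sigma:A[G]\to D[G]$ of $\theta$. A map $V$ on a Hilbert $I$-module $\CE$ is always extended to $\CE[G]$ by $V(\xi\lambda_g)=V(\xi)\lambda_g$.

The next lemma takes the place of an absorption theorem. It combines excision, as used in \cite{MS2}, with averaging over orthogonal translates, as used in \cite{GS2,Gar}.

\begin{lemma}\label{lem:embed}
Let $\pi$ be a representation of $A$ on a countably generated Hilbert $I$-module $\CE$. There is a linear map $V$ from $\CE$ to the columns $J^2$ with
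\[
V(\xi)^*V(\eta)=\xi^*\eta,\quad M_2(I)V(\xi)=0,\quad(\sigma(a)\oplus0)V(\xi)=V(\pi(a)\xi)
\]
for all $\xi,\eta\in\CE$ and $a\in A[G]$.
\end{lemma}
\begin{proof}
We send $\pi(1)\CE$ into the first coordinate and its complement into the second. For the complement only the first two identities matter, and Step 1 below provides them when applied to $\IC$ instead of $A$. So we assume that $\pi$ is unital and construct $V:\CE\to J$.

Let $K\ni1$ be a finite symmetric subset of $G$. Apply Lemma \ref{lem:Bernoulli} to $q(D)$, and let $P$ be the indicator of the event that $\mathsf x_1<\mathsf x_g$ for all $g\in K\setminus\{1\}$. Then $P\beta_g(P)=0$ for these $g$, and $\tau(Ps)=\tau(s)/|K|$ for $s\in q(D)$. Lift $P$ to a positive contraction $f\in B_\infty$. For a separable $G$-subalgebra $D_1$ containing $D$ and $f$, put
\[
X(D_1)=\{v\in J:(D_1\cap J)v=0,\ fv=v\}.
\]
Left multiplication by $\sigma(A)$ is a unital $*$-representation of the \cstar-algebra $A$ on this Hilbert $J$-module.

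\textbf{Step 1:} For every $D_1$, there is an $A$-linear map $V_0:\CE\to X(D_1)$ preserving inner products.

By a diagonal argument applied to a dense sequence $(\xi_i)$ in $\CE$, it suffices to approximate each completely positive map $A\to M_m(J)$, in particular $a\mapsto(\xi_i^*\pi(a)\xi_j)_{i,j\leq m}$, pointwise by maps $a\mapsto(v_i^*\sigma(a)v_j)_{i,j}$ with $v_i\in X(D_1)$. The set of maps that can be so approximated for every $D_1$ is closed under sums: choose the second family after enlarging $D_1$ to contain the first. By nuclearity, we may factor through $M_k$. By Choi's description of maps on $M_k$, and the Krein--Milman theorem for the states of $M_k(A)$, it then suffices to treat
\[
a\mapsto b^*\big(\omega(c_s^*ac_t)\big)_{s,t}\,b,
\]
where $\omega$ is a pure state of $A$, $c_1,\dots,c_k\in A$ and $b\in M_{k,m}(J)$.

By excision \cite{AAP}, there is $d\in A_+$ of norm one with $dc_s^*ac_td\approx\omega(c_s^*ac_t)d^2$ for $a$ in a given finite set. After a small perturbation, $dd'=d'$ for some non-zero $d'\in A_+$. With a local unit $e$ for $D_1$, put $y=(1-e)f\sigma(d')^*\sigma(d')f$. Then $(D_1\cap J)y=0$ and $fy=y=\sigma(d)y$. Fullness gives $\inf_\tau\tau((y-\delta)_+)>0$ for some $\delta>0$.

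Let $x\in J$ be a positive contraction acting approximately as a unit on the entries of $b$, and let $\eps>0$. For positive lifts $(x_n),(y_n)$ and large $n$, Theorem \ref{thm:known}\ref{comparison} gives $(x_n-\eps/2)_+\precsim(y_n-\delta)_+$. So there are $r_n\in\overline{(y_n-\delta)_+B}$ with $r_n^*r_n=(x_n-\eps)_+$. They define $r\in J\cap\overline{yB_\infty}$. Thus $r\in X(D_1)$ and $\sigma(d)r=r$, and $v_i=\sum_t\sigma(c_t)rb_{ti}$ gives the required approximation.

\textbf{Step 2:} Put $V^k(\xi)=\sigma(\lambda_k)V_0(\pi(\lambda_k)^*\xi)\in J$ for $k\in G$. Since $(D_1\cap J)[G]$ annihilates the range of $V_0$, each $V^k$ preserves inner products, its range is annihilated by $I$, and
\[
\sigma(a)V^k(\xi)=\sigma(\lambda_{gk})\sigma(\lambda_{gk}^*a\lambda_k)V_0(\pi(\lambda_k)^*\xi)=V^{gk}(\pi(a)\xi)\qquad(a\in A\lambda_g).
\]
If $1\neq k^{-1}l\in K$, then $f\sigma(\lambda_k)^*\sigma(\lambda_l)f\in(D_1\cap J)[G]$, so $V^k$ and $V^l$ have orthogonal ranges.

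Take a vector $\zeta$ as in the definition of amenability, with support $F$, and a finite set $K_0\ni1$. Choose $K\supset(K_0F)^{-1}K_0F$ above. Then $V(\xi)=\sum_kV^k(\pi(\zeta(k))\xi)$ preserves inner products. For $a\in A$ and $g\in K_0$,
\[
\|\sigma(a\lambda_g)V(\xi)-V(\pi(a\lambda_g)\xi)\|\leq\|a\,\tilde\alpha_g\zeta-\zeta a\|\,\|\xi\|.
\]
A last diagonal argument removes the error.
\end{proof}

Let $\pi$ and $V$ be as in the lemma, and put $\CF=I^2\oplus\CE$. The map $\tilde V(b,\xi)=b+V(\xi)$ preserves inner products. Hence $\rho(\xi\eta^*)=\tilde V(\xi)\tilde V(\eta)^*$ defines a degree-preserving $*$-homomorphism $\rho:\IK(\CF)\to M_2(J)[G]$, which is the identity on $M_2(I)[G]$. Write $\Sigma=(\sigma\oplus0)\oplus\pi$.

\begin{lemma}\label{lem:transfer}
For each representation $\Pi\equiv\Sigma$ on $\CF$, the formula $\Pi^\flat=(\sigma\oplus0)+\rho\circ(\Pi-\Sigma)$ defines a morphism $A\to M_2(B_\infty)$ lifting $\theta\oplus0$. Moreover:
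\begin{enumerate}
\item $(\psi\oplus\pi)^\flat=\psi$ for each morphism $\psi:A\to M_2(D)$ lifting $\theta\oplus0$;
\item $(\ad(U)\circ\Pi)^\flat=\ad(1+\rho(U-1))\circ\Pi^\flat$ for each unitary $U\equiv1$ on $\CF$;
\item $[\Pi_1^\flat,\Pi_0^\flat]$ is the image of $[\Pi_1,\Pi_0]\in KK^G(A,I)$ in $KK^G(A,J)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $(\sigma(a)\oplus0)\rho(k)=\rho(\Sigma(a)k)$, and likewise on the right. Furthermore, $\rho$ sends $\Sigma(a)\Sigma(a')-\Sigma(aa')$ to $(\sigma(a)\sigma(a')-\sigma(aa'))\oplus0$, and similarly for adjoints. Expanding the products proves the first assertion, (i) and (ii). Finally, $\Pi_i^\flat(a)\tilde V(\xi)=\tilde V(\Pi_i(a)\xi)$, and $\Pi_1^\flat-\Pi_0^\flat$ maps into the range of $\rho$. So (iii) follows from \ref{K4}, applied to the submodule generated by $\tilde V(\CF)$.
\end{proof}

\begin{theorem}\label{thm:lifts}
Here a lift always means a morphism.
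\begin{enumerate}
\item\label{l1} Unital lifts $\phi,\psi:A\to B_\infty$ of $\theta$ with $[\phi,\psi]=0$ in $KK^G(A,J)$ are unitarily equivalent.
\item\label{l2} For each lift $\psi:A\to M_2(B_\infty)$ of $\theta\oplus0$ and each $y\in KK^G(A,J)$, there is another lift $\phi$ with $[\phi,\psi]=y$.
\item\label{l3} If $\psi$ is a lift of $\theta\oplus0$ with $[\psi(1)]=[1]$ in $K_0(B_\infty)$, then there is a unital lift $\phi$ of $\theta$ with $[\phi\oplus0,\psi]=0$.
\item\label{l4} Let $E\subset B_\infty$ be a $G$-subalgebra containing $B$ and $J$ such that $\theta$ maps into $q(E)$. Let $x\in KK^G(A,E)$ satisfy $x_*[1]=[1]$, and $[q]\circ x=[\theta]$ in $KK^G(A,q(E))$. Then $x$ is the class of a unital lift of $\theta$.
\end{enumerate}
\end{theorem}
\begin{proof}
\ref{l1}: This could be based on \cite{Sz26}; we argue directly, cutting down exponentials as in \cite{GS1}. Choose $D$ so that $\phi,\psi$ map into $D$ and $[\phi,\psi]=0$ in $KK^G(A,I)$. By \ref{K2}, there is a unital representation $\pi$ on some $\CE$ with the following property. Writing $\Phi=\phi\oplus\pi$ and $\Psi=\psi\oplus\pi$, there is a path of essential unitaries on $I\oplus\CE$, essentially commuting with $\Phi$, from $1$ to a unitary $W$ with $\ad(W)\circ\Phi=\Psi$. Hence $W=Ue^{ic_1}\cdots e^{ic_m}$, where $U\equiv1$ is unitary and the $c_j$ are self-adjoint and essentially commute with $\Phi(A[G])$.

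Let $(e_n)$ be an approximate unit of compact operators that is quasicentral for $\Phi(A[G])$ and the $c_j$. Let $c=c_j$, and let $T\equiv\Phi(a)$ for some $a\in A[G]$. Then $[e_nce_n,c]\to0$ and $[e_nce_n-c,T]\to0$, so $\ad(e^{ie_nce_n})(T)\to\ad(e^{ic})(T)\equiv\Phi(a)$. By induction, the unitaries $U_n=U\prod_je^{ie_nc_je_n}\equiv1$ satisfy $\ad(U_n)\circ\Phi\to\Psi$. By Lemma \ref{lem:transfer} and a diagonal argument, a unitary in $M_2(B_\infty)$ conjugates $\phi\oplus0$ to $\psi\oplus0$. Its first diagonal entry conjugates $\phi$ to $\psi$.

\ref{l2}: Choose $D$ so that $\psi$ maps into $M_2(D)$ and $y=[\pi_1,\pi_0]$ for representations on $\ell^2(I)$. Apply Lemma \ref{lem:transfer} with $\pi=\pi_0$, and put $\phi=(\psi\oplus\pi_1)^\flat$.

\ref{l3}: Represent $\psi(1)$ by projections in $M_2(B)$. Eventually they are full and have the class $[1]$. By \ref{thm:known}\ref{comparison}, there is $w\in M_2(B_\infty)$ with $w^*w=\psi(1)$ and $ww^*=1\oplus0$. Then $q(w)$ is a unitary of the corner $B^\infty$. As it lifts to a unitary, we can arrange $q(w)=1\oplus0$. Put $\phi\oplus0=\ad(w)\circ\psi$. The cycle of $(\phi\oplus0,\psi)$ is a compact perturbation of the degenerate one given by $w$.

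\ref{l4}: Choose a separable $G$-subalgebra $B\subset D_0\subset E$ over which $x$ is defined, such that $[q]\circ x=[\theta]$ holds in $KK^G(A,Q)$ for $Q=q(D_0)$. Let $e$ be a local unit for $D_0$, put $D=\cstar(D_0,e)$, and take $\sigma$ with values in $D_0[G]$.

The ideal $\CH=\overline{(1-e)I}$ is annihilated by $D_0\cap J$, so it carries a unital representation of $Q$. Together with the essential projection $1-e$, this is an odd cycle; call its class $\partial\in KK_1^G(Q,I)$. By \ref{K4}, its pullback to $D_0$ has the class of $(I,1-e)$, which is a compact perturbation of the degenerate cycle $(I,1)$. Thus $\partial\circ[\theta]=\partial\circ[q]\circ x=0$.

By \ref{K2}, there are representations $\pi',\pi''$ on modules $\CE',\CE''$ such that $(1-e)\oplus1\oplus0$ is operator homotopic to a projection $P$ commuting with $\theta\oplus\pi'\oplus\pi''$. Homotopic projections in a quotient are conjugate by a liftable unitary. So some unitary $W$ essentially commutes with this representation and satisfies $WPW^*\equiv(1-e)\oplus1\oplus0$. Cutting the representation by $P$ and conjugating by $W$ gives a representation
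\[
\Pi_0\equiv(1-e)\sigma\oplus\pi'\oplus0\quad\text{on }\CE=\CH\oplus\CE'\oplus\CE''.
\]
On $I\oplus\CH$, the self-adjoint unitary
\[
R=\begin{pmatrix}e^{1/2}&(1-e)^{1/2}\\(1-e)^{1/2}&-e^{1/2}\end{pmatrix}
\]
satisfies $R(0\oplus(1-e)\sigma(a))R\equiv\sigma(a)\oplus0$. Let $R$ act on $I^2\oplus\CE$ through the first copy of $I$ and $\CH$. Then $\Pi=\ad(R)\circ(0\oplus\Pi_0)\equiv\Sigma$ for $\pi=0\oplus\pi'\oplus0$. Hence $\psi=\Pi^\flat:A\to M_2(E)$ lifts $\theta\oplus0$.

Now enlarge $D_0$ to contain the coefficients of $\psi$, and define $e$ and $D$ anew. The map $q(d)\mapsto(1-e)d$, for $d\in D_0$, is a completely positive contractive section of $D\to Q$. It is equivariant, also after stabilization, because $e$ is central and fixed. By \ref{K3}, $x-[\psi]$ comes from $KK^G(A,J)$. Finish with \ref{l2} and \ref{l3}.
\end{proof}

\section{The classification theorem}

We begin with an existence theorem. As in \cite{Gar}, the lift is constructed inside the preimage of an algebra that is fixed by all reindexings.

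\begin{theorem}\label{thm:existence}
Let $A$ be a unital, separable, nuclear, amenable $G$-algebra and $B$ admissible. Let $h:T(B)\to T(A)$ be an equivariant continuous affine map whose values are faithful, and let $\kappa\in KK^G(A,B)$ be compatible with $h$. Then there is a unital morphism $\phi:A\to B$ that induces $h$ and satisfies $[\iota]\circ[\phi]=[\iota]\circ\kappa$ in $KK^G(A,B_\infty)$.
\end{theorem}
\begin{proof}
Let $\theta:A\to\CM_B$ induce $h$. It is full by compactness of $T(B)$. Apply \ref{thm:lifts}\ref{l4} to $E=q^{-1}(\CM_B)$. We obtain a unital lift $\psi$ with $[\psi]=[\iota]\circ\kappa$ in $KK^G(A,D)$, for some separable $G$-subalgebra $B\subset D\subset E$. Each $r^*|_D$ agrees with the inclusion of $D$ modulo $J$, and exactly on $B$. So this pair defines $z\in KK^G(D,J)$ with $z\circ[\iota]=0$. Hence
\[
[r^*\psi,\psi]=z\circ[\psi]=z\circ[\iota]\circ\kappa=0.
\]
Now use \ref{thm:lifts}\ref{l1} and Lemma \ref{lem:repar}.
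\end{proof}

\begin{lemma}\label{lem:extend}
Let $A$ and $B$ be simple and admissible, and suppose that there is a unital morphism $A\to B_\infty$. For each separable $G$-subalgebra $A\subset S\subset A_\infty$, the restriction map $KK^G(S,J_B)\to KK^G(A,J_B)$ is surjective.
\end{lemma}
\begin{proof}
Unital morphisms on $A$ are full, by simplicity. So by \ref{thm:lifts}\ref{l2}, every class is $[\phi,\psi]$ for morphisms $A\to M_2(B_\infty)$. Represent these by maps $\phi_n,\psi_n$. Fix representatives $(s_k)_k$ for the elements $s$ of a countable dense graded $\IQ[i]$-$*$-subalgebra of $S[G]$, constant on a dense subset of $A[G]$. If $k(n)\to\infty$ slowly enough, then $s\mapsto(\phi_n(s_{k(n)}))_n$ and $s\mapsto(\psi_n(s_{k(n)}))_n$ extend to morphisms on $S$. They agree modulo $M_2(J_B)$ and restrict to $\phi$ and $\psi$.
\end{proof}

The next argument is Schafhauser's \cite{Sch2}.

\begin{prop}\label{prop:rigid}
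Let $A$ and $B$ be simple and admissible, and let $\phi:A\to B$ be a unital morphism inducing a homeomorphism $h$. Suppose that
\begin{enumerate}[label=\textup{(\alph*)}]
\item\label{ra} some unital morphism $\psi_0:B\to A_\infty$ induces $h^{-1}$;
\item\label{rb} $\phi^*:KK^G(B,J_C)\to KK^G(A,J_C)$ is bijective for $C\in\{A,B\}$.
\end{enumerate}
Then $\phi$ is approximately unitarily equivalent to an isomorphism.
\end{prop}
\begin{proof}
Let $\mu,\nu$ be unital morphisms from $A$ or $B$ to $C_\infty$ that agree on limit traces. By \ref{thm:tracial}\ref{t1}, there is a unitary $u\in C_\infty$ such that $\langle\mu,\nu\rangle=[\ad(u)\circ\mu,\nu]$ is defined. By \ref{thm:tracial}\ref{t2} and \eqref{eq:zero}, this class does not depend on $u$. By \ref{thm:lifts}\ref{l1}, it vanishes exactly when $\mu$ and $\nu$ are unitarily equivalent, written $\mu\sim\nu$.

We may assume $q\psi_0\phi=q\iota$. Choose $y$ with $\phi^*y=[\iota,\psi_0\phi]$, and note that $y_*[1]=0$. By \ref{thm:lifts}\ref{l2} and \ref{l3}, there is a unital $\psi_1:B\to A_\infty$ with $[\psi_1,\psi_0]=y$. Then $[\psi_1\phi,\iota]=0$, so $\psi_1\phi\sim\iota$.

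For every $r$ we get $r^*\psi_1\phi\sim\iota\sim\psi_1\phi$. Thus $\phi^*\langle r^*\psi_1,\psi_1\rangle=0$, and $r^*\psi_1\sim\psi_1$. Lemma \ref{lem:repar} gives $\psi:B\to A$ with $\iota\psi\phi\sim\iota$. Next, $\phi^*\langle\iota\phi\psi,\iota\rangle=\langle\iota\phi\psi\phi,\iota\phi\rangle=0$, so also $\iota\phi\psi\sim\iota$. Hence $\phi$ and $\psi$ are mutually inverse up to approximate unitary equivalence. Elliott intertwining for cocycle morphisms \cite[Section 4]{Sz21} gives the conclusion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
The class of an isomorphism is compatible with the map it induces on traces, by Theorem \ref{thm:class}.

Conversely, let $\kappa$ and $h$ be given, and let $\phi$ be provided by Theorem \ref{thm:existence}. Applying $(h^{-1})_*$ to $[j_B]\circ\kappa=h_*[j_A]$ gives $[h^{-1}]\circ\kappa=[j_A]$. So $\kappa^{-1}$ is compatible with $h^{-1}$, and Theorem \ref{thm:existence} yields \ref{prop:rigid}\ref{ra}. The classes $[\phi]$ and $\kappa$ become equal in some separable $G$-subalgebra of $B_\infty$. By Lemma \ref{lem:extend}, this implies $\phi^*=\kappa^*$ on $KK^G(B,J_C)$ for $C\in\{A,B\}$, which gives \ref{prop:rigid}\ref{rb}. We obtain an isomorphism that induces $h$ and agrees with $\kappa$ in $KK^G(A,B_\infty)$.
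\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $\phi$ be the given morphism and $h$ the induced homeomorphism. Put $Y=T(A)$, which is an amenable $G$-space. By convexity, the unit map $\eta:\IC\to C(Y)$ is a weak equivalence. Theorem \ref{thm:BC} shows that $\eta\circ\mathsf D=(\mathsf D\otimes1)\circ(1_{\mathsf P}\otimes\eta)$ is invertible. So $\eta_A=1_A\otimes\eta$ has a right inverse. The class $\phi_Y=[\phi]\otimes1_{C(Y)}$ is invertible, too.

It follows that $\phi^*$ is injective on classes of the form $z\circ\eta_B$. Indeed, $z\circ\eta_B\circ[\phi]=0$ means $z\circ\phi_Y\circ\eta_A=0$, which forces $z=0$.

By Lemma \ref{lem:weights}, there are morphisms $m_C:C\otimes C(Y)\to C_\infty$ with $m_C\circ\eta_C=\iota$, for $C\in\{A,B\}$. Put
\[
x=[m_A]\circ\phi_Y^{-1}\circ\eta_B\in KK^G(B,A_\infty).
\]
Then $x\circ[\phi]=[\iota]$, and in particular $x_*[1]=[1]$. Let $\theta:B\to\CM_A\subset A^\infty$ induce $h^{-1}$. Applying $\theta$ entrywise extends it to a morphism $B_\infty\to A^\infty$, so its class in $KK^G(B,A^\infty)$ factors through $\eta_B$. By \ref{thm:tracial}\ref{t1}, $\phi^*[\theta]=[q\iota]=\phi^*([q]\circ x)$. Hence $[\theta]=[q]\circ x$, and \ref{thm:lifts}\ref{l4} with $E=A_\infty$ gives \ref{prop:rigid}\ref{ra}.

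By Lemma \ref{lem:extend}, every class in $KK^G(B,J_C)$ factors through $\eta_B$, so $\phi^*$ is injective there. By the same lemma, every class in $KK^G(A,J_C)$ factors through $[\iota]=x\circ[\phi]$, so $\phi^*$ is surjective. Thus Proposition \ref{prop:rigid} applies.

For the last assertion, take $A\to A\otimes\CB$; the unit map $\IC\to\CB$ is a weak equivalence by \cite{CEKN}.
\end{proof}

By Lemma \ref{lem:weights} and \cite{Oz}, only exact groups have admissible $G$-algebras. Suzuki \cite{Suz} constructed amenable actions of free groups on unital simple AF algebras. To see that dropping the Haagerup property is not an empty gain, we give examples for every exact group.

\begin{example}\label{ex:exact}
Let $G$ be exact. For finite sets $F,K\subset G$ with $K=K^{-1}$, let $\Omega=\prod_g\Prob(gF)$, with the action $(t\omega)_g=t\,\omega_{t^{-1}g}$. This is the Bernoulli shift over $\Prob(F)$. Put
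\[
Y(\eps)=\{\omega\in\Omega:\|\omega_g-\omega_{gk}\|_1\leq\eps\text{ for all }g\in G,\ k\in K\}.
\]
By exactness, $Y(\eps)\neq\emptyset$ if $F$ is large enough \cite{Oz}.

For $\eps'<\eps$, we construct a continuous equivariant map $\Phi:Y(\eps')\times\Omega\to Y(\eps)$ such that every $\Phi(y,\cdot\,)$ is a retraction. Choose $C>0$ and $0<c<1$ with $C^{-1}+2(c^{-1}-1)\leq\eps-\eps'$. Let $d$ be the left-invariant word metric of $K$, with infinite values allowed. Define
\[
v_g=\max_{k\in K}(\|\omega_g-\omega_{gk}\|_1-\eps)_+,\qquad s_g=\sup_{l\in G}c^{d(g,l)}\min(1,Cv_l),
\]
and $\Phi(y,\omega)_g=(1-s_g)\omega_g+s_gy_g$. For $k\in K$ we have $|s_g-s_{gk}|\leq(c^{-1}-1)s_g$, and also $(1-s_g)v_g\leq s_g/C$. So the coordinates at $g$ and $gk$ differ by at most
\[
(1-s_g)(\eps+v_g)+s_g\eps'+2|s_g-s_{gk}|\leq\eps.
\]
If $\omega\in Y(\eps)$, then all $s_g$ vanish, as required.

Now let $K_n$ exhaust $G$, and choose $F_n$ so that the corresponding space $Y_n(1/n)$ is non-empty. The spaces $X_i=\prod_nY_n((1+1/i)/n)$ are amenable, as witnessed by the coordinates at $1\in G$. Taking products of the maps above gives equivariant maps $X_{i+1}\times Z^G\to X_i$ that are surjective on each slice $\{y\}\times Z^G$, where $Z=\prod_n\Prob(F_n)$. As $Z$ is a continuous image of $[0,1]$, the algebra $C(Z^G)$ embeds unitally and equivariantly into $\CB$. We obtain equivariant embeddings
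\[
C(X_i)\otimes\CB^{\otimes i}\to C(X_{i+1})\otimes\CB\otimes\CB^{\otimes i},
\]
under which each non-zero element vanishes nowhere on $X_{i+1}$ and so becomes full. The inductive limit is simple, unital, nuclear, amenable, has traces, and has $\CB$ as a tensor factor. Hence it is admissible.
\end{example}

\section{Reduction to traces on crossed products}

From now on, $G$ is amenable. For any $G$-algebra $M$, the functor $KK^G(-,M)$ is cohomological and turns countable sums into products. For non-separable $M$, this holds because countably many separable subalgebras lie in a single one.

\begin{lemma}\label{lem:dual}
Suppose that $K_0(M)$ is divisible, $K_1(M)=0$, and the natural map $K_0(M)\to K_0(M\rtimes G)$ has a left inverse $\epsilon$. Then for $X\in\CL$, the map
\[
KK^G(X,M)\to\Hom(K_0(X\rtimes G),K_0(M)),\qquad x\mapsto\epsilon\circ(x\rtimes G)_*,
\]
is bijective.
\end{lemma}
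\begin{proof}
This is a natural transformation between cohomological functors that turn countable sums into products. For $X=C_0(G)$ it is the identity of $K_0(M)$. For the suspension of $C_0(G)$, both sides vanish.
\end{proof}

If the action on $M$ is trivial, then the trivial representation of $G$ provides $\epsilon$. If $B$ is admissible and all its traces are invariant, then the lemma applies to $\CM_B$ with $\epsilon(z)(\tau)=\hat\tau(z)$, by \ref{thm:known}\ref{rr0} and Corollary \ref{cor:functor}.

\begin{lemma}\label{lem:acyclic}
Let $B$ be admissible. If $x\in KK^G(X,X')$ induces an isomorphism on the non-equivariant groups $KK_*(-,\CM_B)$, then it induces an isomorphism on $KK_*^G(-,\CM_B)$.
\end{lemma}
\begin{proof}
Let $N$ be a cone of $x$, so that $KK_*(N,\CM_B)=0$. Let $H\subset G$ be finite. The algebra $\CM_\CB$ contains $L^\infty$ equivariantly. Recording where $(\mathsf x_g)_{g\in H}$ is minimal gives an $H$-equivariant unital embedding $C(H)\subset L^\infty$. So $\CM_B\to\CM_{B\otimes\CB}$ factors $H$-equivariantly through $\CM_B\otimes C(H)$. By Corollary \ref{cor:functor}, $KK_*^H(N,\CM_B)$ therefore embeds into
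\[
KK_*^H(N,\CM_B\otimes C(H))=KK_*(N,\CM_B)=0.
\]
Thus $KK_*^G(N\otimes C_0(G/H),\CM_B)=0$ for all finite $H$. Since $N\cong N\otimes\mathsf P$, Theorem \ref{thm:BC}\ref{Dirac} gives $KK_*^G(N,\CM_B)=0$.
\end{proof}

The following contains Theorem \ref{C}.

\begin{theorem}\label{thm:numerical}
Let $B$ be admissible.
\begin{enumerate}
\item\label{n1} Suppose that all traces on $B$ are invariant. Let $A$ be a unital, separable, nuclear $G$-algebra satisfying the non-equivariant UCT. Let $\kappa\in KK^G(A,B)$, and let $h:T(B)\to T(A)$ be equivariant, continuous and affine. Then $[j_B]\circ\kappa=[h]$ if and only if $\hat\tau\circ(\kappa\rtimes G)_*=\widehat{h(\tau)}$ for all $\tau\in T(B)$.
\item The cocycle action on $B$ is exterior equivalent to a genuine action if and only if some class in $KK^G(\IC,B)$ is compatible with the map $T(B)\to T(\IC)$.
\end{enumerate}
\end{theorem}
\begin{proof}
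(i): Choose $L\to A$ as in \ref{thm:BC}\ref{cell}. Both algebras lie in the UCT class, so this is a non-equivariant $KK$-equivalence. By Lemmas \ref{lem:acyclic} and \ref{lem:dual}, a class $z\in KK^G(A,\CM_B)$ is therefore determined by the maps $\hat\tau\circ(z\rtimes G)_*$. A morphism inducing $h$ preserves degrees, so it pulls the dual trace of $\tau$ back to that of $h(\tau)$. The claim follows.

(ii): A unital morphism $\IC\to B$ is a family of unitaries $u_g\in B$ for which $g\mapsto u_g\lambda_g$ is multiplicative. This is exactly a perturbation to a genuine action. Now apply Theorems \ref{thm:class} and \ref{thm:existence}.
\end{proof}

\section{Cocycle actions on strongly self-absorbing \cstar-algebras}

Let $G$ be torsion-free and amenable. By Theorem \ref{thm:BC}, a class in $KK^G$ is invertible as soon as it is invertible in $KK$, and every separable $G$-algebra satisfying the UCT lies in $\CL$. In particular $\IC\in\CL$, so $KK^G_*(\IC,-)$ inverts all morphisms that are isomorphisms on $K$-theory. Applied to the inclusion of an ideal into the mapping cone of the quotient map, this shows that $KK^G_*(\IC,-)$ has six-term sequences for all equivariant extensions.

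By the Baum--Connes isomorphism \cite{HK} and the Chern character,
\[
\Hom(K_0(\cstar(G)),\IR)=\Hom(K_0(BG),\IR)=\prod_{k\geq0}H^{2k}(G;\IR).
\]
The subset $\sH(G)$ consists of the homomorphisms with $[1]\mapsto1$. Its neutral element is given by the trivial representation. By Atiyah's $L^2$-index theorem \cite{At}, it is also given by the canonical trace.

\begin{defi}
An \emph{orientation} of a unital $G$-algebra $C$ is a class $x\in KK^G(\IC,C)$ that restricts to $[1_C]\in K_0(C)$. Given an invariant trace $\tau$ on $C$, put $\chi(x)=\hat\tau\circ(x\rtimes G)_*\in\sH(G)$.
\end{defi}

\begin{rem}\label{rem:chern}
Suppose that $G$ acts trivially on $C$. Then $KK^G(\IC,C)\cong RK^0(BG;C)$, compatibly with exterior products \cite{Kas}, \cite[Section 7]{MN}. The Chern character $\ch_\tau(x)$ is obtained by pairing $x$ with $K_0(BG)$ and applying $\tau$. By naturality of assembly, it is $(x\rtimes G)_*$ followed by the product of $\tau$ with the trivial representation. By the K\"unneth theorem for $\cstar(G)$, the trivial representation may be replaced here by the canonical trace. Thus $\chi=\ch_\tau$, and in particular $\chi(y\otimes x)=\chi(y)\chi(x)$ for trivial actions.
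\end{rem}

Let $\CD$ be a finite strongly self-absorbing \cstar-algebra. Write $\CD_\gamma$ for $\CD$ with a cocycle action $\gamma$, and $\CR_\gamma$ for its tracial completion. Let $\upsilon:\IC\to\CD_{\id}$ be the unit map. By Remark \ref{rem:chern}, $\sH_\CD(G)$ is the set of values of $\chi$ on the orientations of $\CD_{\id}$. If $\gamma$ is strongly outer, then \ref{thm:tracial}\ref{t3} gives a trace-preserving morphism
\begin{equation}\label{eq:R}
\CR_{\id}\to\CR_\gamma.
\end{equation}
It is an isomorphism on $K$-theory, and hence on $KK_*^H(\IC,-)$ for every subgroup $H\subset G$.

We recall from \cite{DW} that both factor embeddings $\CD\to\CD\otimes\CD$ are $KK$-equivalences, and that $\upsilon^*:KK_*(\CD,S\otimes\CD)\to K_*(S\otimes\CD)$ is bijective for separable $S$.

\begin{lemma}\label{lem:orient}
Let $\gamma$ be strongly outer or trivial, with an orientation $x$.
\begin{enumerate}
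\item There is an invertible $\hat x\in KK^G(\CD_{\id},\CD_\gamma)$ with $\hat x\circ\upsilon=x$.
\item $\sH_\CD(G)$ is a group, and the values of $\chi$ on the orientations of $\CD_\gamma$ form the coset $\sH_\CD(G)\chi(x)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The classes $1\otimes x$ and $\upsilon\otimes1$ with codomain $\CD_{\id}\otimes\CD_\gamma$ are invertible in $KK$, and so in $KK^G$. Put $\hat x=(\upsilon\otimes1)^{-1}\circ(1\otimes x)$. This proves (i).

The orientations of $\CD_\gamma$ are then the classes $\hat x\circ y$, where $y$ is an orientation of $\CD_{\id}$. Trace-preserving morphisms preserve $\chi$, so $\chi(\hat x\circ y)=\chi(y\otimes x)$. For the same reason, in the strongly outer case we may replace $x$ by its image over $\CR_\gamma$, and then by its preimage under \eqref{eq:R}. Remark \ref{rem:chern} gives $\chi(\hat x\circ y)=\chi(y)\chi(x)$. For trivial $\gamma$, this says that $\sH_\CD(G)t=\sH_\CD(G)$ for all $t\in\sH_\CD(G)$, so this set is a group.
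\end{proof}

To realize the invariant, we imitate the construction of $\CZ$ from a trace-collapsing endomorphism due to R{\o}rdam--Winter \cite{RW}. This is where we need Theorem \ref{thm:existence} for non-simple algebras. We also use the non-equivariant classification of unital, separable, simple, nuclear, $\CZ$-stable UCT algebras and their embeddings, and the known range of its invariant; see \cite{CGSTW}.

\begin{prop}\label{prop:range}
For every $t\in\sH(G)$, there is a strongly outer cocycle action on $\CZ$ with an orientation $x$ such that $\chi(x)=t$.
\end{prop}
\begin{proof}
Let $\IF\subset\IR$ be a countable field containing the values of $t$ on $K_0(\cstar(G))$. Let $F_1$ and $F_2$ be classifiable algebras with a unique trace, trivial $K_1$, and
\[
(K_0(F_1),[1])=(\IF,1),\qquad(K_0(F_2),[1])=(\IF\oplus\IF/\IZ,(1,0)),
\]
where the trace is the first coordinate. Give them the trivial action. There is a unital $*$-homomorphism $p:F_2\to F_1$ inducing the first projection. By the UCT and divisibility, $KK$-classes between these algebras are just homomorphisms of $K_0$-groups. Let $s_0,s_1\in KK(F_1,F_2)$ be $a\mapsto(a,0)$ and $a\mapsto(0,a+\IZ)$.

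The dual trace maps $K_0(F_1\otimes\cstar(G))$ into $\IF$. So Lemma \ref{lem:dual} gives an orientation $y$ of $F_1$ with $\chi(y)=t$. Let $\mu\in KK(F_1\otimes F_1,F_1)$ be multiplication on $\IF$, and put $\hat y=\mu\circ(1\otimes y)\in KK^G(F_1,F_1)$. This class is the identity on $K$-theory, hence invertible, and $\hat y^{-1}\circ y$ is the class of the unit map. Therefore
\[
\kappa_0=s_0\quad\text{and}\quad\kappa_1=s_0+s_1\circ\hat y^{-1}
\]
preserve the class of the unit and satisfy $[p]\circ\kappa_i=1$ and $\kappa_0\circ y=\kappa_1\circ y$.

Put $B_i=F_i\otimes\CB$, and identify it with $F_i$ in $KK^G$. Since $p$ preserves traces and $[p]\circ\kappa_i=1$, Theorems \ref{thm:numerical}\ref{n1} and \ref{thm:existence} give unital morphisms $\phi_0,\phi_1:B_1\to B_2$ with $[\iota]\circ[\phi_i]=[\iota]\circ\kappa_i$. In fact $[\phi_i]=\kappa_i$. Indeed, by Lemma \ref{lem:dual} these classes are determined by their maps into $K_0(B_2\rtimes G)$. This group embeds into $K_0((B_2\rtimes G)_\infty)$, and hence into $K_0((B_2)_\infty\rtimes G)$.

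Consider the graded algebra
\[
C[G]=\{f\in C([0,1],B_2)[G]:f(i)\in\phi_i(B_1[G])\text{ for }i=0,1\}.
\]
It has a unitary in each degree, because $U(B_2)$ is connected. So it defines a unital $G$-algebra $C$, which is an extension of $B_1\oplus B_1$ by the suspension of $B_2$. Up to sign, the boundary map is $(a,b)\mapsto\kappa_1\circ b-\kappa_0\circ a$. On $K_0$ it is $(a,b)\mapsto(b-a,b+\IZ)$, whence $K_0(C)=\IZ[1]$ and $K_1(C)=0$. On $KK^G(\IC,-)$ it annihilates $(y,y)$, which therefore lifts to an orientation $x$ of $C$.

The algebra $C$ is nuclear, satisfies the UCT, and has a faithful trace. Its simple quotients are $B_1$ and $B_2$. Its extreme traces are the point evaluations followed by the trace of $B_2$. These are invariant, and the evaluations are homotopic morphisms. Hence all traces of $C$ induce the same map on $K_0(C\rtimes G)$, and all of them give $\chi(x)=t$. The same holds for the admissible $G$-algebra $C'=C\otimes\CB$.

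By \ref{thm:numerical}\ref{n1}, the identity class of $C'$ is thus compatible with the constant map onto a faithful trace. Theorem \ref{thm:existence} realizes this map by a unital endomorphism of $C'$, which sends non-zero elements to full ones. The stationary inductive limit is a simple, nuclear, $\CZ$-stable $G$-algebra with a unique trace, satisfying the UCT, and having the $K$-theory of $\IC$ with $[1]$ as generator. So the underlying \cstar-algebra is $\CZ$. Tensor once more with $\CB$, and take the image of $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
By Lemma \ref{lem:orient}, the coset of $\chi(x)$ is an invariant of an orientable, strongly outer cocycle action. For a genuine action it is neutral, as one sees from the unit map. Every coset occurs, by tensoring the examples of Proposition \ref{prop:range} with $\CD_{\id}$.

Suppose that $\gamma$ and $\gamma'$ have the same invariant. Choose orientations with $\chi(x)=\chi(x')$, and put $\kappa=\hat x'\circ\hat x^{-1}$. Then $\kappa\circ x=x'$, so $\kappa$ preserves the class of the unit. Let $h$ be the unique map on traces. By Lemma \ref{lem:dual}, the equality $\chi(x')=\chi(x)$ says that
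\[
[j]\circ\kappa\circ x=[h]\circ x\quad\text{in }KK^G(\IC,\CR_{\gamma'}).
\]
We claim that $x$ can be cancelled. Let $N$ be the non-equivariant cone of $\IC\to\CD$. The map $\CR\to\CM_{\CD\otimes\CD}$ factors through $\CR\otimes\CD$. So by Corollary \ref{cor:functor}, $KK_*(N,\CR)$ embeds into $KK_*(N,\CR\otimes\CD)=0$. Lemma \ref{lem:acyclic} proves the claim. Thus $\kappa$ is compatible with $h$, and Theorem \ref{A} applies.

Let $\CD=\CQ$. The class $[1]\in K_0(\CQ_\gamma\rtimes G)$ has infinite order, because of the trace. By Lemma \ref{lem:dual}, there is a unit-preserving $z\in KK^G(\CQ_\gamma,\CQ_{\id})$. It is invertible, and $z^{-1}\circ\upsilon$ is an orientation. The same lemma shows that $\sH_\CQ(G)=1+\prod_{k\geq1}H^{2k}(G;\IQ)$. The logarithm identifies the quotient with $\prod_{k\geq1}H^{2k}(G;\IR/\IQ)$.

Finally, let $G=\IZ^d$, and let $\CD$ satisfy the UCT. Then $K_1(\CD)=0$, and the trace identifies $K_0(\CD)$ with a subring $\Lambda\subset\IQ$ \cite{TW}. We show by induction on $k$ that $KK_*^{\IZ^k}(\IC,\CD_\gamma)$ embeds into $KK_*^{\IZ^k}(\IC,\CR_\gamma)$; this is true for $k=0$. With $g$ the $(k+1)$-st generator, consider the Pimsner--Voiculescu sequence
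\[
\cdots\to KK_*^{\IZ^{k+1}}(\IC,M)\to KK_*^{\IZ^k}(\IC,M)\xrightarrow{1-g_*}KK_*^{\IZ^k}(\IC,M)\to\cdots.
\]
By \eqref{eq:R}, the map $1-g_*$ vanishes for $M=\CR_\gamma$. By the induction hypothesis, it vanishes for $M=\CD_\gamma$. Both sequences thus break into short exact sequences, which gives the induction step. It also follows that all restriction maps are surjective, so $\gamma$ is orientable.

The Chern character maps $K^0(\IT^d)$ onto the even integral cohomology. The classifying group is therefore
\[
\Big(1+\bigoplus_{k\geq1}{\textstyle\bigwedge^{2k}}\IR^d\Big)\Big/\Big(1+\bigoplus_{k\geq1}{\textstyle\bigwedge^{2k}}\Lambda^d\Big).
\]
For $\Lambda=\IZ$, this is a compact connected abelian Lie group of dimension $2^{d-1}-1$.
\end{proof}

\begin{example}
For $s\in\IR\setminus\IZ$, the element $1+s\,e_1\wedge e_2\wedge e_3\wedge e_4$ defines a strongly outer cocycle action of $\IZ^4$ on $\CZ$ that is not cocycle conjugate to a genuine action. Since $\chi$ commutes with restriction, it becomes cocycle conjugate to a genuine action on every subgroup of rank at most three.
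\end{example}

\begin{rem}\label{rem:open}
Three questions are not settled here. Firstly, we do not know whether the UCT can be dropped from Theorem \ref{C}(i). For trivial $G$, this would turn Theorem \ref{A} into \cite[Conjecture D]{Sch2} as originally stated. Secondly, the cocycle conjugacy in Theorem \ref{A} is shown to agree with $\kappa$ only in $KK^G(A,B_\infty)$. Thirdly, Theorem \ref{A} also classifies the non-orientable strongly outer cocycle actions on $\CD$, but we have not determined the range of the invariant for them.
\end{rem}

\end{document}
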